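# Almost multiplicative unitaries in finite dimension and their correction

Claude

*Autonomous unpublished manuscript*

**Résumé.** Un unitaire de $\mathcal H\otimes\mathcal H$, où $\mathcal H$ est de dimension finie, qui vérifie l'équation pentagonale à $\varepsilon$ près en norme est à distance au plus $C\varepsilon$ d'un unitaire multiplicatif, la constante $C$ étant absolue. Un énoncé analogue vaut pour les $6j$-symboles de tout anneau de fusion.

**Abstract.** Let $\mathcal H$ be a finite dimensional Hilbert space. We show that a unitary on $\mathcal H\otimes\mathcal H$ which satisfies the pentagon equation up to $\varepsilon$ in norm lies within $C\varepsilon$ of a multiplicative unitary, where $C$ is an absolute constant. We prove the analogous statement for the $6j$-symbols of an arbitrary fusion ring. Thus finite quantum groups and unitary fusion categories are stable in the sense of Ulam, uniformly in their size.

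&nbsp;

This article is about unitaries which satisfy the pentagon equation only up to a small error.

We start from the setting of Baaj, Blanchard and Skandalis [3]: a unitary $V\in\mathcal L(\mathcal H\otimes\mathcal H)$, with $\mathcal H$ finite dimensional. If $V_{12}V_{13}V_{23}=V_{23}V_{12}$, this one equation produces a Kac algebra, with its Haar state, counit and antipode. Every finite dimensional Kac algebra arises in this way ([4], §4). The pre-subgroups of $V$ are then separated by a distance which does not depend on $\mathcal H$ ([3], 3.6). One may ask whether the equation itself is as robust: *is an almost multiplicative unitary close to a multiplicative one, whatever the dimension?*

**Theorem A.** — *There is an absolute constant $C$ such that, for every finite dimensional Hilbert space $\mathcal H$ and every unitary $V$ on $\mathcal H\otimes\mathcal H$, there is a multiplicative unitary $W$ on the same space with*
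$$\|V-W\|\le C\,\|V_{12}V_{13}V_{23}-V_{23}V_{12}\|.$$

The error in the equation is at most five times the distance to the set of solutions, so these two quantities are equivalent. The same method applies to the pentagon equation of tensor categories.

**Theorem B.** — *There are absolute constants $\varepsilon_0>0$ and $C$ with the following property. Suppose that unitary $F$-matrices for a fusion ring satisfy all the pentagon equations up to $\varepsilon\le\varepsilon_0$ in operator norm. Then they lie within $C\varepsilon$ of the $F$-matrices of a unitary fusion category with that fusion ring.*

Nothing is assumed about the behaviour of the given matrices with respect to the unit or to duality.

In a fixed dimension, or for a fixed ring, a qualitative statement follows from compactness; the content of the theorems is their uniformity. It is known that exact solutions cannot be deformed. This is Ştefan's theorem for Hopf algebras [16], with explicit bounds in the $C^*$-case due to Blanchard [5], and Ocneanu's theorem for fusion categories (*cf.* [8], [12], and [2] for algebra objects). Uniform stability theorems are known for representations of groups [11] and of quantum groups [6], and for homomorphisms of algebras ([10], [1]). In all these results an exact object is given, and one averages over it. Closest in spirit to ours is Kitaev's theorem [13] that finite dimensional approximate $C^*$-algebras are uniformly close to true ones. We know of no earlier uniform result for approximate solutions of the pentagon equation.

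We borrow three tools: the iteration of Kazhdan and Johnson, the Davydov–Yetter complex with its contraction by partial traces (*cf.* [8], [12]), and the Riesz projections in completely bounded norm used in [13]. The difficulty is that the contraction rests on a commuting square condition, which expresses the existence of the antipode or of duals. The usual derivations of this condition do not survive an error independent of the dimension, and most of our work goes into obtaining it.

The paper is organized as follows. The first section sets up a language common to the two theorems. In the second, we reduce the commuting square condition to a statement about eigenvalues. We prove this statement for fusion rings in the third section, and for almost multiplicative unitaries in the fourth. Theorems A and B are proved in the fifth section. The sixth gives consequences for sub-objects, rigidity and unitarizability.

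## 1. Preliminaries.

**Notation.** — The constants $C$, and those implicit in $O(\cdot)$, are absolute. "Small" means smaller than a suitable absolute constant. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_1$, $\|\cdot\|_2$ for the norms associated with a trace. Scalar products are linear in the second variable.

**1.1.** — We fix a finite set $I$ of *labels*, Hilbert spaces $H_{ab}^c$ of finite dimension $N_{ab}^c$, and numbers $q_a>0$ such that
$$\sum_cN_{ab}^cq_c=q_aq_b,\qquad \sum_bN_{ab}^cq_b=q_aq_c,\qquad \sum_aN_{ab}^cq_a=q_bq_c.\tag{1}$$
Put $Q=\sum q_a^2$ and $\mu(a)=q_a^2/Q$. Two cases concern us.

* **(M)** There is one label, $H=\mathcal H$ and $q=n=\dim\mathcal H$.
* **(F)** $I$ is the basis of a fusion ring ([7], ch. 3), the $N_{ab}^c$ are its structure constants and the $q_a$ its Frobenius–Perron dimensions. We write $\mathbf 1$ for the unit and $\bar a$ for the dual of $a$.

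**1.2.** — View $[m]=\{0,\dots,m\}$ as a convex polygon. The edges $\{i-1,i\}$ are its *sides*, the edge $\{0,m\}$ is its *base*, and $1,\dots,m-1$ are its *inner* vertices. For a triangulation $T$ put
$$\mathcal H_T=\bigoplus_\ell\ \bigotimes_{ijk\in T,\ i<j<k}H^{\ell(ik)}_{\ell(ij)\,\ell(jk)},$$
where $\ell$ runs over the labellings of all edges of $T$. For $m=1$ this is $\mathbf C^I$.

Let $\mathcal B_T$ be the algebra of operators which preserve the labels of the sides. Let $\mathcal A_T$ be the subalgebra of those which also preserve the label of the base. On the block of $\mathcal B_T$ with side labels $a_1,\dots,a_m$ we use the trace $\tau_0=\prod(q_{a_i}/Q)\,\mathrm{Tr}$. On $\mathcal A_T$ we use $\tau=q_c\tau_0$, where $c$ is the label of the base. By (1), $\tau(1)=1$.

The *ear* at a vertex is the triangle it forms with its two neighbours. If $T'$ is obtained from $T$ by removing an ear, we embed $\mathcal A_{T'}$ in $\mathcal A_T$ by acting trivially on the ear. By (1), this embedding preserves $\tau$. Its adjoint keeps the blocks in which the cut edge has a fixed label $c$, and then takes the partial trace over the ear with weights $q_aq_b/(Qq_c)$, where $a,b$ label its two other edges. For an inner vertex, the same formulas apply to the algebras $\mathcal B$ with the trace $\tau_0$.

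**1.3.** — An *associator* is a unitary $V:\mathcal H_{\{013,123\}}\to\mathcal H_{\{012,023\}}$ which preserves the four boundary labels. It defines a *flip* $V_{jk}$ in any quadrilateral $i<j<k<l$ of a triangulation. Its *defect* is
$$\varepsilon(V)=\|V_{12}V_{13}V_{23}-V_{23}V_{12}\|,$$
where both products go from $\{014,124,234\}$ to $\{012,023,034\}$.

In case (F), the blocks of $V$ are the $F$-matrices, and $\varepsilon(V)$ is the largest error in the pentagon equations. In case (M), number each triangle by its middle vertex. Then $\mathcal H_T=\mathcal H^{\otimes(m-1)}$, an associator is any unitary on $\mathcal H\otimes\mathcal H$, and $V_{jk}$ is the usual leg notation.

We fix $V$ and write $\varepsilon=\varepsilon(V)$. Flips in quadrilaterals with disjoint interiors commute. By Mac Lane's theorem [14], these commutations and the pentagons generate all relations between paths of flips. We only use $m\le6$ and finitely many paths. Hence *two paths with the same ends give unitaries which differ by $O(\varepsilon)$.*

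**1.4.** — Let $\mathcal A_m\subset\mathcal B_m$ be the algebras of the *fan*, the triangulation of $[m]$ whose diagonals all contain the first vertex. For $x\in\mathcal A_m$ and $0\le i\le m+1$, let $x^{(i)}$ be $x$ acting on the fan of $[m+1]\setminus\{i\}$, completed by the ear at $i$. Define $d_i:\mathcal A_m\to\mathcal A_{m+1}$ by
$$d_0x=(V_{12}\cdots V_{1m})\,x^{(0)}(V_{12}\cdots V_{1m})^*,\qquad d_1x=x^{(1)},$$
$$d_ix=V_{i-1,i}\,x^{(i)}V_{i-1,i}^*\quad(2\le i\le m),\qquad d_{m+1}x=x^{(m+1)}.$$
These are unital trace preserving $*$-homomorphisms. Their adjoints $\partial_i$ are unital, trace preserving and completely positive, and $\partial_id_i=\mathrm{id}$. For inner vertices, $d_i$ and $\partial_i$ extend to the algebras $\mathcal B$.

For a linear map $S$ between two of our algebras, put $|||S|||=\max(\|S\|_{cb},\|S^*\|_{cb})$. This norm is submultiplicative. It dominates the norm of $S\otimes\mathrm{id}_{M_r}$ on $L^1$ and, by interpolation, the norm of $S$ on $L^2$. We write $S\approx S'$ when $|||S-S'|||=O(\varepsilon)$.

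**1.5. Lemma.** — *a) For $i<j$ we have $d_jd_i\approx d_id_{j-1}$.*

*b) If $i<j$ are non-adjacent vertices of $[m+1]$, then on $\mathcal A_m$*
$$\partial_jd_i\approx d_i\partial_{j-1},\qquad \partial_id_j\approx d_{j-1}\partial_i.\tag{2}$$
*For inner vertices, both assertions hold on the algebras $\mathcal B$ as well.*

*Proof.* In a), both maps let an operator act on the polygon deprived of $i$ and $j$, and then carry it to the fan by flips. Flips in the complement of that polygon commute with the operator, so 1.3 applies.

In b), take a triangulation containing the ears at $i$ and $j$. There, adding one ear commutes exactly with tracing out the other. Passing to the fans costs $O(\varepsilon)$ by 1.3. ∎

**1.6. Lemma.** — *Let $S$ act on one of our algebras, with $|||S|||\le2$ and $|||S^2-S|||\le\eta\le1/8$. The eigenvalues of $S$ lie within $2\eta$ of $0$ or of $1$. If none is near $1$, then $|||S|||=O(\eta)$.*

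*Proof.* An eigenvalue satisfies $|\lambda^2-\lambda|\le\eta$. The binomial series defines
$$\widetilde S=\tfrac12\Big(1+(2S-1)\big(1+4(S^2-S)\big)^{-1/2}\Big),$$
and $|||S-\widetilde S|||=O(\eta)$. This is the spectral idempotent of $S$ for the eigenvalues near $1$, so it vanishes if there are none. ∎

## 2. Two averaging operators.

We now turn to the relations (2) for adjacent inner vertices. In this section and the next, $\varepsilon$ is small.

**2.1.** — Put
$$\Phi=\partial_2d_1,\quad E=d_1\partial_1\quad\text{on }\mathcal B_2,\qquad\qquad F=\partial_2d_3\quad\text{on }\mathcal A_2.$$
For $x\in\mathcal A_2$ and $y\in\mathcal B_2$, the operators $d_3x$ and $d_1y$ commute. We put $x*y=\partial_2(d_3x\,d_1y)$, so that $\Phi y=1*y$ and $Fx=x*1$. In case (M), we have $E=\tau(\cdot)1$ and
$$x*y=(\mathrm{id}\otimes\tau)\big(V^*(x\otimes y)V\big).$$

Let $e_a$ and $p_c$ be the projections of $\mathcal A_2$ which fix the label $a$ on the side $01$ and the label $c$ on the base. Then $E$ is the trace preserving expectation onto the span of the $p_c$. The maps $\Phi$ and $\Phi^*$ are bimodule maps over this span, so $\Phi E=E\Phi=E$. From (1) and 1.2 we get
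$$\tau(e_ap_c)=\mu(a)\mu(c),\qquad\Phi^*(e_a)=\mu(a)1,\tag{3}$$
$$\tau_0(d_3x\,d_1y)=\sum_a\mu(a)^{-1}\tau(xp_a)\,\tau_0(e_ay).\tag{4}$$
For $y\in\mathcal A_2$, formula (4) also holds with $\tau$ in place of $\tau_0$.

Let $x,x'\in\mathcal A_2$ and $y\in\mathcal B_2$ act on the triangles $012$, $023$ and $034$, and let $Z\in\mathcal B_4$ be their product. Then
$$(x*x')*y=\partial_2\partial_2Z,\qquad x*(x'*y)=\partial_2\partial_3Z,\qquad\text{and}\qquad\partial_2\partial_2\approx\partial_2\partial_3.\tag{5}$$
The last relation is the adjoint of a case of 1.5.a).

**2.2. Proposition.** — *a) We have $\Phi^2\approx\Phi$ and $F^2\approx F$.*

*b) On $\mathcal A_2$ we have $F\Phi\approx\Phi F\approx\tau(\cdot)1$.*

*Proof.* Lemma 1.5 gives
$$\Phi^2\approx\partial_2\partial_3d_1d_1\approx\partial_2\partial_2d_2d_1=\Phi,\qquad F^2\approx\partial_2\partial_2d_4d_3\approx\partial_2\partial_3d_3d_3=F,$$
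$$\Phi F\approx\partial_2\partial_3d_1d_3\approx\partial_2\partial_2d_4d_1\approx F\Phi.$$
So Lemma 1.6 applies to $\Phi F-\tau(\cdot)1$, and it suffices to exclude an eigenvalue $1+O(\varepsilon)$.

Let $x$ be an eigenvector for such an eigenvalue, with $\|x\|_2=1$. Then $\tau(x)=0$. By the relations above, $\|\Phi x-x\|_2$ and $\|Fx-x\|_2$ are $O(\varepsilon)$. Since
$$\|d_1x-d_2x\|_2^2=2-2\,\mathrm{Re}\langle x,\Phi x\rangle,$$
and likewise for $d_3$ and $F$, we obtain $\|d_1x-d_3x\|_2=O(\sqrt\varepsilon)$.

Let $x'$ and $x''$ be the orthogonal projections of $x$ onto the spans of the $p_a$ and of the $e_a$. They have trace zero, so they are orthogonal by (3). By (4) and the Cauchy–Schwarz inequality,
$$|\langle d_3x,d_1x\rangle|\le\|x'\|_2\|x''\|_2\le\tfrac12 .$$
This is a contradiction. ∎

**2.3. Definition.** — *The associator $V$ is* ergodic *if $\Phi-E$ has no eigenvalue of modulus at least $1/2$.*

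**2.4. Proposition.** — *If $V$ is ergodic, then $\Phi\approx E$. Moreover (2) holds for all vertices $i<j$ of $[m+1]$, except possibly the pairs $(0,1)$, $(m,m+1)$ and $(0,m+1)$.*

*Proof.* The first assertion follows from 2.2.a) and Lemma 1.6.

It remains to treat two adjacent inner vertices $i$ and $i+1$. Take a triangulation $T$ of $[m]$ containing the ear at $i$. Let $\mathcal K=\bigoplus_c\mathcal K_c$ be the space attached to the rest of $T$, graded by the label of the cut edge. Then $\mathcal A_T$ lies in the corner of $\mathcal L(\mathcal K)\otimes\mathcal B_2$ cut by the projection $\sum_c1_{\mathcal K_c}\otimes p_c$.

Up to $O(\varepsilon)$, the maps $\partial_{i+1}d_i$, $\partial_id_{i+1}$ and $d_i\partial_i$ become the restrictions of $\mathrm{id}\otimes\Phi$, $\mathrm{id}\otimes\Phi^*$ and $\mathrm{id}\otimes E$. We conclude by $\Phi\approx E$. ∎

## 3. The case of a fusion ring.

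Here the unit of the ring is available. We apply Proposition 2.2 to a density concentrated on it.

**3.1. Proposition.** — *In case (F), every associator of small defect is ergodic.*

*Proof.* On $\mathcal B_m$, the norm $\|\cdot\|_1$ refers to $\tau_0$. For $x\in\mathcal A_2$ and $y\ge0$ in $\mathcal B_2$, formulas (3) and (4) give
$$\tau_0(d_3|x|\;d_1\Phi y)=\tau(|x|)\,\tau_0(y).\tag{6}$$
An arbitrary $y$ is a combination, with coefficients $\pm1,\pm i$, of four positive elements whose traces add up to at most $2\|y\|_1$. Hence
$$\|x*\Phi y\|_1\le2\,\tau(|x|)\,\|y\|_1.\tag{7}$$

Put $\omega=Qp_{\mathbf 1}$. Then $\tau(\omega)=1$ and $\Phi\omega=\omega$. By 2.2.b),
$$\tau(|F\omega-1|)=O(\varepsilon).\tag{8}$$

Suppose that $(\Phi-E)y=\lambda y$, with $|\lambda|\ge1/2$ and $\|y\|_1=1$. Then $Ey=0$ and $y=\lambda^{-1}\Phi y$. By (7) and (8),
$$\|1*y-(\omega*1)*y\|_1=O(\varepsilon).$$
Apply (5) to $\omega$, $1$ and $y$. Decompose $y$ as above and use (6) with $x=F\omega$; this gives $\|Z\|_1\le4$. Therefore
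$$\|\Phi y-\omega*\Phi y\|_1=O(\varepsilon).\tag{9}$$

Since $\omega$ fixes the label $\mathbf 1$ on its base, $\omega*\Phi y=\omega*(e_{\mathbf 1}\Phi y)$. Each space $\bigoplus_cH_{\mathbf 1b}^c$ has dimension one, so the algebra $e_{\mathbf 1}\mathcal B_2$ is spanned by the $e_{\mathbf 1}p_c$. By (3),
$$\tau_0(e_{\mathbf 1}p_c\,\Phi y)=\mu(\mathbf 1)\,\tau_0(p_cy)=0.$$
Thus $e_{\mathbf 1}\Phi y=0$, and (9) gives $|\lambda|=O(\varepsilon)$, a contradiction. ∎

**3.2. Corollary.** — *In case (F), an associator of defect zero defines a unitary fusion category with the given fusion ring.*

*Proof.* It defines a semisimple $C^*$-category with a tensor product and a unitary associativity constraint. Tensoring by $\mathbf 1$ on either side is an equivalence, so $\mathbf 1$ is a unit object ([7], 2.1).

By (8), $F\omega=1$. On the block $H_{a\mathbf 1}^a$, this equality reads $q_a^2|t_a|^2=1$. Here $t_a$ is the entry of $V$ with side labels $a,\bar a,a$, base label $a$, and both diagonals labelled $\mathbf 1$.

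So one can choose morphisms $\mathbf 1\to a\otimes\bar a$ and $\bar a\otimes a\to\mathbf 1$ which satisfy the zigzag identity on $a$. The zigzag on $\bar a$ is then a non-zero idempotent scalar, hence the identity. Every simple object therefore has duals. ∎

## 4. Almost multiplicative unitaries are almost biunitary.

We are now in case (M), where there is no unit to start from. We first show that the operator Schmidt coefficients of $V$ are concentrated, and deduce the existence of an approximate antipode. Until 4.5 we only assume that
$$\|V_{12}V_{13}V_{23}-V_{23}V_{12}\|_2\le\varepsilon,\qquad0<\varepsilon\le1,$$
for the normalized trace. The unitary $\Sigma V^*\Sigma$, where $\Sigma$ is the flip of $\mathcal H\otimes\mathcal H$, satisfies the same hypothesis.

**4.1.** — Put $\mathcal A=\mathcal L(\mathcal H)$ and $L=L^2(\mathcal A,\tau)$. The *marginals* of a unit vector in a tensor product are its reduced density matrices. We compare them in the usual trace norm $\|\cdot\|_{\rm tr}$.

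Write the Schmidt decomposition of the unit vector $V\in L\otimes L$ as
$$V=\sum_i\sqrt{\lambda_i}\;a_i\otimes s_i,\qquad\lambda_i>0,\quad\sum\lambda_i=1.$$
Its second marginal $\sigma$ has the eigenvectors $s_i$ and the eigenvalues $\lambda_i$. Complete the $s_i$ to an orthonormal basis of $L$, with $\lambda_k=0$ for the new indices. As $V$ is unitary,
$$\sum\lambda_is_i^*s_i=\sum\lambda_is_is_i^*=1.\tag{10}$$

The unit vectors $P=V_{13}V_{23}$ and $P^0=V_{12}^*V_{23}V_{12}$ of $L^{\otimes3}$ are at distance at most $\varepsilon$. The third marginal of $P^0$ is $\sigma$. Since
$$P=\sum\sqrt{\lambda_i\lambda_j}\;a_i\otimes a_j\otimes s_is_j,$$
the numbers $\lambda_i\lambda_j|\langle s_k,s_is_j\rangle|^2$ define a probability on the triples $(i,j,k)$. We consider the random variables
$$X=\log\lambda_i,\qquad Y=\log\lambda_j,\qquad A=\log\lambda_k\in[-\infty,0].$$

**4.2. Lemma.** — *a) $X$ and $Y$ have the law $\nu=\sum\lambda_i\delta_{\log\lambda_i}$. The law of $A$ differs from $\nu$ by at most $\varepsilon$ on every event.*

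*b) We have $\mathbf E\,e^{A-X}\le1$ and $\mathbf E\,e^{A-Y}\le1$.*

*Proof.* The first part of a) follows from (10), and the second from $\|P-P^0\|_2\le\varepsilon$. By Bessel's inequality and (10),
$$\mathbf E\,e^{A-Y}\le\sum_{i,k}\lambda_i\lambda_k\|s_i^*s_k\|_2^2=1.$$
The case of $X$ is symmetric. ∎

**4.3. Lemma.** — *Let $t$ be a median of $\nu$ and put $R=\varepsilon^{-1/2}$. Then $\mathbf P(|Y-t|\ge R)=O(\varepsilon^{1/2})$.*

*Proof.* Let $\phi$ be non-decreasing, $R^{-1}$-Lipschitz, with values in $[0,1]$. By 4.2,
$$\mathbf E\big(\phi(A)-\phi(Y)\big)_+\le R^{-1}\,\mathbf E(A-Y)_+\le R^{-1},\qquad|\mathbf E\phi(A)-\mathbf E\phi(Y)|\le\varepsilon.$$
Hence $\mathbf E|\phi(A)-\phi(Y)|\le2R^{-1}+\varepsilon$. The same holds for $X$, so
$$\mathbf E|\phi(X)-\phi(Y)|^2\le\eta,\qquad\text{where }\eta=4R^{-1}+2\varepsilon.$$

Put $V^\phi=\sum\phi(\log\lambda_i)\sqrt{\lambda_i}\,a_i\otimes s_i$, and let $D=V^*V^\phi$ and $D'=V^\phi V^*$. Then
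$$\|D_{13}-D'_{23}\|_2^2=\|V^\phi_{13}V_{23}-V_{13}V^\phi_{23}\|_2^2=\mathbf E|\phi(X)-\phi(Y)|^2\le\eta.$$
As $D'_{23}$ is trivial on the first leg and $D_{13}$ on the second, both $D$ and $D'$ lie within $\sqrt\eta$ of $1\otimes L$.

Replacing $V$ by $\Sigma V^*\Sigma$ does not change $\nu$, and turns $D'$ into $\Sigma D^*\Sigma$. So $D$ also lies within $\sqrt\eta$ of $L\otimes1$. The projections onto these two subspaces commute, and their product is the trace. Consequently
$$\mathrm{Var}\,\phi(Y)=\|D-(\tau\otimes\tau)(D)\|_2^2\le2\eta.$$

Now $\mathrm{Var}\,\phi(Y)\ge\mathbf P(\phi(Y)=0)\,\mathbf P(\phi(Y)=1)$. Take for $\phi$ the function which rises linearly from $0$ to $1$ on $[t,t+R]$, and then the one which does so on $[t-R,t]$. We get $\mathbf P(|Y-t|\ge R)\le8\eta$. ∎

Let $\mathbf V$ be the unitary on $\mathcal H\otimes L$ given by $V$, its second leg acting by left multiplication. Let $\rho=n^{-1}1\otimes\sigma$.

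**4.4. Lemma.** — *We have $\|\mathbf V\rho\mathbf V^*-\rho\|_{\rm tr}=O(\varepsilon^{1/8})$.*

*Proof.* Let $\psi$ be the nearest point map onto $[t-R,t+R]$, and put $U=\psi(A)-\psi(Y)$. By 4.2.a) and 4.3, we have $U=A-Y$ outside an event of probability $O(\varepsilon^{1/2})$. Everywhere $U\le(A-Y)_+$. Hence
$$\mathbf E\,e^U\le1+O(\varepsilon^{1/2}),\qquad\mathbf E\,U\ge-2R\varepsilon=-2\varepsilon^{1/2}.$$
Since $(e^{U/2}-1)^2\le e^U-1-U$, it follows that $\mathbf E(e^{U/2}-1)^2=O(\varepsilon^{1/2})$. Therefore
$$\mathbf E\,e^{(A-Y)/2}\ge1-O(\varepsilon^{1/4}).$$

Computing in the basis $(s_k)$, we find
$$\mathrm{Tr}\big(\rho^{1/2}\mathbf V\rho^{1/2}\mathbf V^*\big)=\sum_{i,j,k}\lambda_i\sqrt{\lambda_j\lambda_k}\,|\langle s_k,s_is_j\rangle|^2=\mathbf E\,e^{(A-Y)/2}.$$
So $\mathbf V\rho^{1/2}\mathbf V^*$ and $\rho^{1/2}$ are at Hilbert–Schmidt distance $O(\varepsilon^{1/8})$. The trace distance of their squares is at most twice as large. ∎

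For a linear map $S$ on $\mathcal A$, its *Choi matrix* $c(S)\in\mathcal A\otimes\mathcal A^{op}$ is defined by
$$(\tau\otimes\tau)\big(c(S)(x\otimes y)\big)=\tau(x\,S(y)).$$
Then $c(\Phi)$ is the product $V^*V$ computed in $\mathcal A\otimes\mathcal A^{op}$. The next theorem thus says that the partial transpose of $V$ is almost unitary.

**4.5. Theorem.** — *We have $\|c(\Phi)-1\|_1=O(\varepsilon^{1/16})$.*

*Proof.* Put $\delta=\varepsilon^{1/8}$. The third marginal $\sigma'$ of $V_{13}^*V_{23}$ is the partial trace of $\mathbf V^*\rho\mathbf V$. By 4.4, it lies within $O(\delta)$ of $\sigma$.

The adjoint of $V_{13}^*V_{23}$ is obtained from it by exchanging the first two legs. Hence $\sigma'$ commutes with the conjugation $J:s\mapsto s^*$ of $L$. The second marginals $\sigma$ and $J\sigma J$ of $V$ and $V^*$ are therefore within $O(\delta)$ of each other. Applying this to $\Sigma V^*\Sigma$, we get the same for their first marginals.

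Recall that if unit vectors $v,v'\in L\otimes L$ have first marginals at trace distance $\theta$, there is a unitary $\kappa$ of $L$ with $\|(1\otimes\kappa)v-v'\|^2\le\theta$ ([17], [15]). We thus have a unitary $\kappa$ with
$$\|(1\otimes\kappa)V-V^*\|_2=O(\sqrt\delta).$$
Now $\kappa_3P^0=V_{12}^*\big((1\otimes\kappa)V\big)_{23}V_{12}$ and $(P^0)^*=V_{12}^*V_{23}^*V_{12}$. Therefore
$$\|\kappa_3P-P^*\|_2=O(\sqrt\delta).$$

Let $\mathcal A\otimes\mathcal L(L)$ act on $L^{\otimes3}$, with $\mathcal A$ multiplying the first leg on the left and $\mathcal L(L)$ acting on the third. The state defined by $P$ has density $\mathbf V\rho\mathbf V^*$. By 4.4, it lies within $O(\delta)$ of a product state whose first factor is $\tau$. So the state defined by $P^*$ lies within $O(\sqrt\delta)$ of such a product.

Restrict this last state to $\mathcal A\otimes\mathcal A^{op}$, the second factor acting by right multiplication. It becomes
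$$x\otimes y\longmapsto\tau(P\,x_1P^*y_3)=\tau(V_{13}\,x_1V_{13}^*\,y_3)=\tau(x\,\Phi(y)).$$
Its density is $c(\Phi)$ and its second marginal is $\tau$. The theorem follows. ∎

This theorem does not see subspaces of small relative dimension. To control them, we return to the operator norm.

**4.6. Proposition.** — *In case (M), every associator of small defect is ergodic.*

*Proof.* Let $\varepsilon>0$ be small, with $\varepsilon(V)\le\varepsilon$, and suppose that $V$ is not ergodic. By 2.2.a) and 1.6, $\Phi$ has an eigenvector $x$ of trace zero with eigenvalue $1+O(\varepsilon)$. Then
$$\|V^*(1\otimes x)V-x\otimes1\|_2=O(\sqrt\varepsilon)\,\|x\|_2.\tag{11}$$
Taking the real or imaginary part, we obtain a non-zero self-adjoint $x$ of trace zero which satisfies (11).

Let $s$ be a median of the eigenvalues of $x$. Both operators $(x-s)_\pm$ have rank at most $n/2$, and one of them, say $y$, satisfies $\|y\|_2^2\ge\|x\|_2^2/2$. A $1$-Lipschitz function does not increase the $L^2$-distance between self-adjoint matrices, so $y$ satisfies (11) too.

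Put $\omega=y^2/\tau(y^2)$. This density has rank at most $n/2$. By (11) for $y$, and then by 2.2.b),
$$\|\Phi\omega-\omega\|_1=O(\sqrt\varepsilon),\qquad\|F\omega-1\|_1=O(\sqrt\varepsilon).\tag{12}$$

The map $K:z\mapsto\omega*z$ is completely positive and trace preserving. It can be written with $n\cdot\mathrm{rank}\,\omega$ Kraus operators, so the density $c(K)$ has rank at most $n^2/2$. Hence
$$\|c(K)-1\|_1\ge1.\tag{13}$$

On the other hand, $\Phi K(z)=1*(\omega*z)$. By (5) and (12), the maps $(\Phi K-K)\otimes\mathrm{id}$ have norm $O(\sqrt\varepsilon)$ on $L^1$. Since $c(S)=(S\otimes\mathrm{id})\,c(\mathrm{id})$ and $c(\mathrm{id})$ is a density,
$$\|c(\Phi K)-c(K)\|_1=O(\sqrt\varepsilon).$$

Put $B=c(\Phi)-1$, so that $c(\Phi K)-1=(\mathrm{id}\otimes K^*)B$. We have $B_-\le1$ and $(\tau\otimes\mathrm{id})B=0$. Hence $g=(\tau\otimes\mathrm{id})|B|=2(\tau\otimes\mathrm{id})B_-$ is at most $2$. As $K^*$ is completely positive and $K(1)=F\omega$,
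$$\|c(\Phi K)-1\|_1\le\tau(g\,F\omega)\le\|B\|_1+2\|F\omega-1\|_1.$$
By 4.5 and (12), we conclude that $\|c(K)-1\|_1=O(\varepsilon^{1/16})$. This contradicts (13). ∎

## 5. Correction of the pentagon equation.

In this section we are in case (M) or (F), and $\varepsilon=\varepsilon(V)$ is small. By 3.1 and 4.6, Proposition 2.4 applies. Put $d=\sum_{i=0}^{m+1}(-1)^id_i$ on $\mathcal A_m$. By 1.5.a), $dd\approx0$.

**5.1. Lemma.** — *Let $m\in\{3,4\}$ and $z\in\mathcal A_m$. There is $h\in\mathcal A_{m-1}$, self-adjoint if $z$ is, such that*
$$\|h\|\le3\|z\|,\qquad\|z-dh\|=O\big(\|dz\|+\varepsilon\|z\|\big).$$

*Proof.* Write $\sim$ for equality up to $O(\|dz\|+\varepsilon\|z\|)$. Put
$$k=\partial_{m-1}z,\qquad z'=\partial_md_{m+1}z+d_mk.$$
By 2.4, $\partial_md_i\approx d_i\partial_{m-1}$ for $i<m$. Applying $\partial_m$ to $dz\sim0$ therefore gives $z'\sim z+(-1)^mdk$. In particular $dz'\sim0$.

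We claim that $d_mz'\sim d_{m+1}z'$. For the term $d_mk$, this follows from 1.5.a). For the other term, use 2.4 in the polygon $[m+2]$:
$$d_m\partial_md_{m+1}\approx\partial_md_{m+1}d_{m+1}\approx\partial_md_{m+2}d_{m+1}\approx d_{m+1}\partial_md_{m+1}.$$

The last two terms of $dz'$ thus cancel, and $\sum_{i\le m-1}(-1)^id_iz'\sim0$. Apply $\partial_{m-1}$ and put $k'=\partial_{m-2}z'$. Since $m-1\ge2$, Proposition 2.4 gives
$$\sum_{i\le m-2}(-1)^id_ik'\sim(-1)^mz'.$$
Moreover
$$d_{m-1}k'\sim\partial_{m-2}d_mz'\sim\partial_{m-2}d_{m+1}z'\sim d_mk'.$$
Hence $dk'\sim(-1)^mz'$, and $h=(-1)^m(k'-k)$ has the required properties. ∎

Let $Z(V)=V_{12}V_{13}V_{23}V_{12}^*V_{23}^*\in\mathcal A_4$, so that $\|Z(V)-1\|=\varepsilon(V)$.

**5.2. Lemma.** — *Put $Z=Z(V)$.*

*a) We have $d_0Z\;d_2Z\;d_4Z=d_5Z\;d_3Z\;d_1Z$.*

*b) For $u\in\mathcal A_3$ unitary, $Z(uV)=d_4u\;d_2u\;d_0u\;Z\;(d_3u)^{-1}(d_1u)^{-1}$.*

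*Proof.* a) In the polygon $[5]$, consider $T=V_{12}V_{13}V_{14}V_{23}V_{24}V_{34}$. Use the equality $V_{12}V_{13}V_{23}=ZV_{23}V_{12}$ in the pentagons which omit $0$, then $2$, then $4$:
$$\begin{aligned}T&=d_0Z\cdot V_{12}V_{13}V_{14}V_{34}V_{23}\\&=d_0Z\,d_2Z\cdot V_{34}V_{12}V_{13}V_{23}\\&=d_0Z\,d_2Z\,d_4Z\cdot V_{34}V_{23}V_{12}.\end{aligned}$$
Next exchange $V_{14}$ and $V_{23}$ in $T$, and use the pentagons which omit $5$, then $3$, then $1$:
$$\begin{aligned}T&=d_5Z\cdot V_{23}V_{12}V_{14}V_{24}V_{34}\\&=d_5Z\,d_3Z\cdot V_{23}V_{24}V_{34}V_{12}\\&=d_5Z\,d_3Z\,d_1Z\cdot V_{34}V_{23}V_{12}.\end{aligned}$$

b) Move the factors $u$ to the left in each of the two products. By 1.4, the product of three flips is multiplied by $d_4u\,d_2u\,d_0u$, and the product of two by $d_1u\,d_3u$. ∎

**5.3. Theorem.** — *There are absolute constants $\varepsilon_0>0$ and $C$ such that, in cases (M) and (F), every associator $V$ with $\varepsilon(V)\le\varepsilon_0$ lies within $C\varepsilon(V)$ of an associator of defect zero.*

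*Proof.* Put $z=(Z-Z^*)/2i$. Then $z$ is self-adjoint, $\|z\|\le\varepsilon$ and $Z=1+iz+O(\varepsilon^2)$. Expanding 5.2.a) to first order gives $\|dz\|=O(\varepsilon^2)$.

By 5.1, there is a self-adjoint $h\in\mathcal A_3$ with $\|h\|\le3\varepsilon$ and $\|z-dh\|=O(\varepsilon^2)$. Put $V'=e^{-ih}V$. By 5.2.b),
$$Z(V')=1+i(z-dh)+O(\varepsilon^2).$$
Thus $\|V'-V\|\le3\varepsilon$ and $\varepsilon(V')\le C_1\varepsilon^2$, for an absolute constant $C_1$.

Choose $\varepsilon_0$ small, with $C_1\varepsilon_0\le1/2$, and repeat the construction with $V'$ in place of $V$. The defect is at least halved at each step. The associators obtained converge to an associator of defect zero, at distance at most $6\varepsilon$ from $V$. ∎

Theorem B follows from 5.3 and 3.2. Theorem A follows from 5.3 when $\varepsilon(V)\le\varepsilon_0$. Otherwise take $W=1$, which is multiplicative and satisfies $\|V-W\|\le2\varepsilon(V)/\varepsilon_0$.

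## 6. Links with sub-objects and rigidity.

The subspaces $H$ such that $V(H\otimes H)=H\otimes H$ are classified in [3]. Theorem A identifies the structure carried by a finite dimensional subspace which is only almost invariant, even when the ambient space has infinite dimension.

**6.1. Corollary.** — *Let $V$ be a multiplicative unitary on any Hilbert space $\mathcal H$. Let $p$ be a projection of finite rank with $\|[V,p\otimes p]\|\le\varepsilon$. There is a multiplicative unitary $W$ on $p\mathcal H$ such that $\|(V-W)(p\otimes p)\|\le C\varepsilon$.*

*Proof.* We may assume that $\varepsilon$ is small. The compression of $V$ to $p\mathcal H\otimes p\mathcal H$ lies within $O(\varepsilon)$ of its unitary polar part $V'$. Each $V_{ij}$ commutes with $p\otimes p\otimes p$ up to $\varepsilon$, so $\varepsilon(V')=O(\varepsilon)$. Apply Theorem A to $V'$. ∎

We now allow invertible solutions of the pentagon equation which are not unitary. An invertible $u\in\mathcal A_2$ acts on them by the *gauge transformation*
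$$W^u=u_{012}\,u_{023}\,W\,u_{013}^{-1}\,u_{123}^{-1}.$$
In case (M) this is conjugation by $u\otimes u$. In case (F) it does not change the monoidal category, up to equivalence. Lemma 5.1 gives the following uniform form of the rigidity theorems of Ştefan and Ocneanu (*cf.* also [5]).

**6.2. Proposition.** — *In cases (M) and (F), let $V$ be a unitary solution and $W$ an invertible solution, with $\delta=\|V-W\|$ small. Then $W^u=V$ for some $u$ with $\|u-1\|=O(\delta)$. If $W$ is unitary, $u$ can be chosen unitary.*

*Proof.* Write $W=e^{iz}V$ with $z\in\mathcal A_3$ and $\|z\|=O(\delta)$. The computation in 5.2.b) gives
$$e^{id_4z}e^{id_2z}e^{id_0z}=e^{id_1z}e^{id_3z},$$
so $\|dz\|=O(\delta^2)$. Apply 5.1 with $m=3$ and $\varepsilon=0$. We get $h\in\mathcal A_2$ with $\|h\|=O(\delta)$ and $\|z-dh\|=O(\delta^2)$. For $v=e^{ih}$,
$$W^v=d_3v\;d_1v\;e^{iz}\,(d_2v)^{-1}(d_0v)^{-1}\,V=\big(1+O(\delta^2)\big)V.$$
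Repeat with $W^v$ in place of $W$. The product of the successive gauge transformations converges to the required $u$. If $W$ is unitary, each $z$ and each $h$ is self-adjoint. ∎

**6.3. Corollary.** — *There is an absolute $\varepsilon_1>0$ such that, in cases (M) and (F), an invertible solution $W$ with $\|W^*W-1\|\le\varepsilon_1$ is gauge equivalent to a unitary solution. In particular, a complex fusion category whose $F$-matrices are all unitary up to $\varepsilon_1$, in some choice of bases, is unitarizable.*

*Proof.* The polar part of $W$ lies within $O(\varepsilon_1)$ of $W$, so its defect is $O(\varepsilon_1)$. Apply 5.3 and then 6.2. ∎

**6.4. Remarks.** — a) The constant $\varepsilon_0$ does not depend on the ring. So the existence of a unitary categorification is always witnessed by a numerical solution of fixed accuracy in operator norm. If there is no unitary categorification, every unitary associator has defect greater than $\varepsilon_0$. Our proofs are effective, but we have not evaluated $\varepsilon_0$.

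b) We have not proved the analogue of Theorem A for the normalized Hilbert–Schmidt norm, where one would allow a small relative change of dimension. It would be a quantum counterpart of the results on almost associative multiplication tables (*cf.* [9]). Under that weaker hypothesis we only obtain Theorem 4.5.
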